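\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks]{hyperref}

\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[numberlike=theorem]{lemma}
\declaretheorem[numberlike=theorem,style=definition]{remark}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Strong Connectivity Oracle for Multiple Failures\\ via Chains of Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short, self-contained construction of a \emph{$k$-fault-tolerant strong connectivity oracle} with $2^{\poly(k)}n^{1+o(1)}$ space and $2^{\poly(k)}n^{o(1)}$ query time. Anand, Saranurak, and Wang recently obtained these bounds from directed flow augmentation, important separators, a min-cut sensitivity oracle, and a recursive decomposition. Our proof invokes none of these results. It also gives a better oracle: ours is deterministic, uses $n(\log n)^{O(k^2)}$ space, and has $(\log n)^{O(k^2)}$ query time.

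The key step is that a path crossing an unknown small cut several times can be made to cross it exactly once, by repeatedly keeping only the edges whose position has a prescribed bit.
\end{abstract}

\section{Introduction}

A \emph{$k$-fault-tolerant strong connectivity oracle} for an $n$-vertex directed graph $G$ receives a set $F$ of at most $k$ edges and decides whether $G-F$ is strongly connected. For constant $k$, one can have linear space with linear query time~\cite{BCR18}, or near-quadratic space with constant query time~\cite{BS19}. Anand, Saranurak, and Wang~\cite{ASW26} nearly achieve the best of both, with a randomized oracle of size $2^{\poly(k)}n^{1+o(1)}$ and query time $2^{\poly(k)}n^{o(1)}$.

Their proof, the only one we are aware of, has three layers. A recursion based on sampling and important separators reduces the problem to instances with a fixed sink. The directed flow-augmentation theorem of Kim, Kratsch, Pilipczuk, and Wahlstr\"om~\cite{KKPW22}, itself a long and delicate result, turns the minimal cuts of each instance into minimum cuts. These are then recognized by an oracle of Ahi, Choudhary, Pande, Pushpraj, and Saggi~\cite{ACPPS}. It is natural to ask:
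\begin{center}
\emph{Can such an oracle be built from first principles?}
\end{center}
We show that it can, and that the bounds improve as a result.

\begin{restatable}{theorem}{mainthm}\label{thm:main}
For every directed graph $G$ and positive integer $k$, there is a deterministic oracle of size $n(\log n)^{O(k^2)}$ that decides, for any set $F$ of at most $k$ edges, whether $G-F$ is strongly connected in time $(\log n)^{O(k^2)}$. In particular, its size is $2^{\poly(k)}n^{1+o(1)}$ and its query time is $2^{\poly(k)}n^{o(1)}$.
\end{restatable}

This implies the main theorem of~\cite{ASW26} (their Theorem~1.1) for all $n$ and $k$. Their extension to $\lambda$-strong connectivity takes one more paragraph, at the end of Section~\ref{sec:oracle}. We neither use nor reprove their rooted flow-augmentation theorems.

\paragraph{Our main technical contribution: covering cuts by chains.}
A \emph{chain} is any sequence of distinct edges; unlike in a path, consecutive edges need not meet. For fixed $s$ and $t$, we construct $(\log n)^{O(k^2)}$ systems of chains such that every minimal $(s,t)$-cut of size at most $k$ is recognized in one of them, just by comparing the positions of its edges with stored numbers (Theorem~\ref{thm:cover}). The same theorem describes the sink sides of these cuts. This description lets us pass from one sink to all sinks without decomposing the graph.

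\paragraph{Roadmap.}
After an overview in Section~\ref{sec:overview} and notation in Section~\ref{sec:prelim}, we prove the covering theorem in Section~\ref{sec:chains} and derive the oracle in Section~\ref{sec:oracle}.

\paragraph{More related work.}
Every step is proved below, but several ideas come from earlier work. Our chains play the role of the witnessing flow paths of~\cite{KKPW22}, and the covering theorem is a form of flow augmentation (Remark~\ref{rem:fa}). As we recall it, the base case of their recursion also strings non-dominated connections between two flow paths into a new path, so we claim no novelty for the idea of Lemma~\ref{lem:extend}. What we add is Lemma~\ref{lem:thin}, which allows this one step to be iterated with no other cases.

Recognizing minimum cuts by pairwise tests follows~\cite{PQ80,ACPPS}. Lemma~\ref{lem:rooted}, and the plan of detecting a rooted cut at a preselected sink inside it, are from~\cite{ASW26}. We select the sinks using Cohen's least-element lists~\cite{Cohen97}, derandomized by conditional expectations. That only few edges into each vertex matter was shown, with the better bound $2^k$, in~\cite{BCR18}.

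\section{Technical Overview}\label{sec:overview}

\paragraph{Covering Cuts by Chains.}
Let $Z$ be an unknown minimal $(s,t)$-cut of size at most $k$. We look for edge-disjoint chains, each of which starts on the source side, crosses once along an edge of $Z$, and stays on the sink side. Suppose that the crossing edges of the chains found so far do not yet form a cut. Then some path leads from the source part of a chain to the sink part of a chain. Among all paths between these two chains, consider those that leave as early and arrive as late as possible. Listed in order, they form a new chain, which does not depend on $Z$ and enters the sink side only along $Z$. It may do so several times. Guessing at most $k-1$ bits of the positions repairs this, and after at most $k$ rounds we have all of $Z$.

\paragraph{Strong Connectivity Oracle.}
An edge cannot store its data for all $n$ sinks. We therefore rank the vertices and assign each minimal rooted cut to the first-ranked vertex of its sink side. The sink sides containing a given vertex $u$ are unions of sets from a few nested families, and under a good ranking a nested family has only logarithmically many first-ranked vertices. So an edge into $u$ needs its data for only a few sinks.

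\section{Preliminaries}\label{sec:prelim}

\paragraph{Graph Notions.}
The graph $G=(V,E)$ may have parallel edges. Space is measured in words, and an edge is named by $O(1)$ words. We write $\log n$ for $\max\{2,\lceil\log_2 n\rceil\}$, so that factors $2^{O(k^2)}$ are absorbed in $(\log n)^{O(k^2)}$. A pair $(u,v)$ \emph{enters} $T\subseteq V$ if $u\notin T$ and $v\in T$, and $\delta^-(T)$ is the set of edges entering $T$. We assume that $G$ is strongly connected, since otherwise every answer is negative, and we fix a root $s$.

\paragraph{Cuts.}
An edge set $Z$ is an \emph{$(s,t)$-cut} if $s$ does not reach $t$ in $G-Z$. It is a \emph{rooted cut} if it is an $(s,t)$-cut for some $t$. For both notions, \emph{minimal} refers to inclusion. The \emph{sink side} of an $(s,t)$-cut $Z$ is the set $T$ of vertices that reach $t$ in $G-Z$. The set $\delta^-(T)$ is an $(s,t)$-cut contained in $Z$, so $Z=\delta^-(T)$ when $Z$ is minimal.

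\begin{lemma}[cf.~{\cite[Lemma 4.1]{ASW26}}]\label{lem:rooted}
For every minimal rooted cut $Z$ there is a nonempty set $T$ such that, for every $t\in T$, $Z$ is a minimal $(s,t)$-cut with sink side $T$.
\end{lemma}

\begin{proof}
Among the strongly connected components of $G-Z$ that $s$ does not reach, let $T$ be the first in a topological order. No edge of $G-Z$ enters $T$, so for each $t\in T$ the set $Z$ is an $(s,t)$-cut with sink side $T$. It is minimal because every $(s,t)$-cut is a rooted cut.
\end{proof}

\section{Covering Cuts by Chains}\label{sec:chains}

Fix a sink $t\ne s$ for this section. A \emph{chain} is a sequence of fewer than $n$ distinct edges $(u_0,v_0),(u_1,v_1),\dots$, whose \emph{positions} are $0,1,\dots$. Its \emph{vertex sequence} is
\[
s,\ u_0,v_0,\ u_1,v_1,\ \dots,\ t.
\]
The steps of this sequence alternate between \emph{jumps} $(s,u_0),(v_0,u_1),\dots$, which need not be edges of $G$, and edges of the chain.

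A \emph{system} is a tuple $\Sigma=(\Pi_1,\dots,\Pi_r)$ of edge-disjoint chains. Let $H_\Sigma$ be $G$ with the edges of these chains deleted. For an edge $e$ of $\Pi_a$, define:
\begin{itemize}
\item $A_\Sigma(e)$: the vertices in the vertex sequence of $\Pi_a$ before the step $e$, including $s$ and the tail of $e$;
\item $B_\Sigma(e)$: the vertices in that sequence after the step $e$, including the head of $e$ and $t$;
\item $R_\Sigma(e)\supseteq B_\Sigma(e)$: the vertices that reach $B_\Sigma(e)$ in $H_\Sigma$.
\end{itemize}
We drop the subscript when $\Sigma$ is clear. As $e$ moves forward along its chain, $A(e)$ grows and $R(e)$ shrinks. An ordered pair $(e,f)$ of edges of $\Sigma$, possibly with $e=f$, is a \emph{conflict} if $A(e)\cap R(f)\neq\emptyset$. We say that $\Sigma$ \emph{certifies} $Z$ if $Z$ consists of one edge from each chain and contains no conflict.

\begin{lemma}\label{lem:sound}
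Suppose $\Sigma$ certifies $Z$, and let $U=\bigcup_{f\in Z}R(f)$. Then $t\in U$, $s\notin U$, and $\delta^-(U)\subseteq Z$. In particular, $Z$ is an $(s,t)$-cut.
\end{lemma}

\begin{proof}
For each $f\in Z$, the set $U$ contains $B(f)\ni t$ and is disjoint from $A(f)\ni s$. So on the chain of $f$, the edges before $f$ have their heads outside $U$, and the edges after $f$ have their tails in $U$. None of them enters $U$. No edge of $H$ enters $U$ either, by the definition of $R(f)$.
\end{proof}

Conversely, a few systems certify all small minimal cuts.

\begin{theorem}\label{thm:cover}
There is a family $\cF_t$ of systems, with at most $k$ chains each and at most $N=(\log n)^{O(k^2)}$ chains in total, with the following property. Every minimal $(s,t)$-cut $Z$ of size at most $k$ is certified by some $\Sigma\in\cF_t$ for which $\bigcup_{f\in Z}R_\Sigma(f)$ is the sink side of $Z$.
\end{theorem}

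We build $\cF_t$ from two operations, neither of which depends on the cut. For the analysis, fix a minimal $(s,t)$-cut $Z=\delta^-(T)$ of size at most $k$, with sink side $T$. Call a chain \emph{compatible} if none of its jumps enters $T$. Its vertex sequence then goes from $s\notin T$ to $t\in T$ and can enter $T$ only along an edge of $Z$. Hence:
\begin{itemize}
\item[$(*)$] A compatible chain contains an edge of $Z$. Its vertex sequence lies outside $T$ before the first such edge, and inside $T$ after the last one.
\end{itemize}
A compatible chain is \emph{tight} if it contains exactly one edge of $Z$.

\subsection{Making a Chain Tight}

To \emph{halve} a chain, write its positions in binary with $\log n$ bits, choose one of the bits and a value $c\in\{0,1\}$, keep the edges whose position has value $c$ in that bit, and renumber. A \emph{thinning} of a chain is the result of at most $k-1$ successive halvings. A chain has at most $(2\log n)^k$ thinnings.

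\begin{lemma}\label{lem:thin}
Every compatible chain has a tight thinning.
\end{lemma}

\begin{proof}
By $(*)$ and $|Z|\le k$, it suffices to show that a compatible chain with at least two edges of $Z$ can be halved to a compatible chain with fewer edges of $Z$.

Take the most significant bit on which the positions of these edges do not all agree. The positions that agree with them on all higher bits form a contiguous block $J_0J_1$ of the chain, where $J_c$ is the part with value $c$ in the chosen bit. Both $J_0$ and $J_1$ contain an edge of $Z$, and the rest of the chain contains none. By $(*)$, the edges before the block lie outside $T$, as does the first vertex of $J_0$. Likewise, the edges after the block lie inside $T$, as does the last vertex of $J_1$.

The jump from $J_0$ to $J_1$ does not enter $T$, so $J_0$ ends inside $T$ or $J_1$ starts outside $T$. Either way, some $J_c$ starts outside $T$ and ends inside $T$. Halve with this value $c$. What remains is some edges before the block, then $J_c$, then some edges after the block. The jumps before $J_c$ end outside $T$, the jumps within $J_c$ are unchanged, and the jumps after $J_c$ start inside $T$. So the new chain is compatible, and it has lost the edges of $Z$ in $J_{1-c}$.
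\end{proof}

\subsection{Adding a Chain}

Let $\Sigma=(\Pi_1,\dots,\Pi_r)$ be a system and let $a,b\in[r]$, possibly equal. Let $x_0,x_1,\dots$ and $y_0,y_1,\dots$ be the vertex sequences of $\Pi_a$ and $\Pi_b$. Call $(i,j)$ a \emph{link} if $x_i$ reaches $y_j$ in $H$, possibly by a path with no edges. A link $(i,j)$ \emph{dominates} a link $(i',j')$ if $i\le i'$ and $j\ge j'$. The links not dominated by any other link can be listed as
\[
(i_1,j_1),\dots,(i_h,j_h),\qquad i_1<\dots<i_h,\quad j_1<\dots<j_h.
\]
For each $c\in[h]$, choose a simple path $Q_c$ from $x_{i_c}$ to $y_{j_c}$ in $H$. These paths are vertex-disjoint: if $Q_c$ met $Q_d$ with $c<d$, then $(i_c,j_d)$ would be a link dominating $(i_c,j_c)$. So the edges of $Q_1,\dots,Q_h$, in this order, are distinct and fewer than $n$. They form a chain $D_{ab}(\Sigma)$, which is edge-disjoint from $\Sigma$.

\begin{lemma}\label{lem:extend}
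Suppose $\Pi_a$ and $\Pi_b$ are tight, and let $f_a$ and $f_b$ be their edges in $Z$. If $(f_a,f_b)$ is a conflict, then $D_{ab}(\Sigma)$ is compatible.
\end{lemma}

\begin{proof}
The conflict gives a link that starts before $f_a$ and ends after $f_b$. Some listed link $(i_c,j_c)$ dominates it, and thus also starts before $f_a$ and ends after $f_b$. By $(*)$, the paths $Q_1,\dots,Q_c$ all start outside $T$, and the paths $Q_c,\dots,Q_h$ all end inside $T$. In particular, $Q_c$ has an edge.

A jump within one path goes from a vertex to itself. Any other jump of $D_{ab}(\Sigma)$ either precedes $Q_c$ and ends at the first vertex of one of $Q_1,\dots,Q_c$, or follows $Q_c$ and starts at the last vertex of one of $Q_c,\dots,Q_h$. So no jump enters $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Fix a simple path $P$ from $s$ to $t$. Put into $\cF_t$ the one-chain system $(\Pi)$ for every thinning $\Pi$ of $P$. Then, for $r=1,\dots,k-1$, add the system $(\Sigma,\Pi)$ for every $r$-chain system $\Sigma\in\cF_t$, all $a,b\in[r]$, and every thinning $\Pi$ of $D_{ab}(\Sigma)$. Each step has at most $k^2(2\log n)^k$ choices, so the number of chains, summed over all systems, is at most
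\[
N:=k^2\bigl(k^2(2\log n)^k\bigr)^k=(\log n)^{O(k^2)}.
\]

The path $P$ is compatible, so by Lemma~\ref{lem:thin} some system in $\cF_t$ has only tight chains. Choose such a system $\Sigma$ with the largest number $r$ of chains, and let $f_1,\dots,f_r$ be their edges in $Z$. Suppose some $(f_a,f_b)$ is a conflict. By Lemmas~\ref{lem:extend} and~\ref{lem:thin}, $D_{ab}(\Sigma)$ has a tight thinning $\Pi$. It contains a further edge of $Z$, so $r<k$ and $(\Sigma,\Pi)\in\cF_t$. This contradicts the choice of $\Sigma$.

Thus $\Sigma$ certifies $\{f_1,\dots,f_r\}\subseteq Z$. This set is an $(s,t)$-cut by Lemma~\ref{lem:sound}, so it equals $Z$ by minimality. Finally, let $U=\bigcup_a R(f_a)$. We have $U\subseteq T$, since each $B(f_a)\subseteq T$ by $(*)$ and $H$ contains no edge of $Z=\delta^-(T)$. We have $T\subseteq U$, since $t\in U$ and $\delta^-(U)\subseteq Z$ by Lemma~\ref{lem:sound}.
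\end{proof}

\begin{remark}\label{rem:fa}
If the jumps of this system are added to $G$ with infinite capacity, then $Z$ remains a cut and the chains carry $|Z|$ units of flow, so $Z$ becomes a minimum cut. Hence $\cF_t$ yields a deterministic flow-augmentation family of size $(\log n)^{O(k^2)}$. The corresponding family in~\cite{KKPW22} has size $2^{O(k^4\log k)}(\log n)^{O(k^3)}$. We do not recover their randomized version, whose success probability is independent of $n$.
\end{remark}

\section{Strong Connectivity Oracle}\label{sec:oracle}

We now prove the main theorem, which we recall.

\mainthm*

Given a ranking of $V$, the \emph{leader} of a nonempty vertex set is its first-ranked vertex. A family of sets is \emph{nested} if it is totally ordered by inclusion.

\begin{lemma}\label{lem:rank}
For any $M$ nested families of nonempty subsets of $V$, there is a ranking of $V$ under which the sets of each family have at most $\log_2(M(n+1))$ distinct leaders.
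\end{lemma}

\begin{proof}
For each family, write $V$ as a list $\sigma$, indexed by $1,\dots,n$, in which every set of the family is a prefix. We hand out the ranks one at a time, in increasing order. Let $p_\sigma$ be the least index of a ranked vertex in $\sigma$, initially $n+1$, and let $z_\sigma$ count how often $p_\sigma$ has changed. A vertex is the leader of a prefix of $\sigma$ only if ranking it changes $p_\sigma$, so it suffices to bound $z_\sigma$.

Suppose the next vertex were chosen uniformly among the unranked ones. Conditioned on $p_\sigma$ changing, its new value is uniform in $\{1,\dots,p_\sigma-1\}$ and has mean $p_\sigma/2$. So $\Phi=\sum_\sigma 2^{z_\sigma}p_\sigma$ is unchanged in expectation, and we can always pick a vertex that does not increase $\Phi$. At the end, $2^{z_\sigma}\le\Phi\le M(n+1)$ for every $\sigma$.
\end{proof}

\paragraph{Construction.}
Compute $\cF_u$ for every $u\ne s$. Each chain $\Pi$ of each system $\Sigma\in\cF_u$ gives a nested family $\{R_\Sigma(f):f\in\Pi\}$. Rank $V$ by applying Lemma~\ref{lem:rank} to all these families, of which there are at most $nN$. For $u\neq s$, define:
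\begin{itemize}
\item $L(u)$: the leaders, other than $s$, of the sets $R_\Sigma(f)$, over all $\Sigma\in\cF_u$ and all edges $f$ of $\Sigma$;
\item $E(u)$: the edges that are the first edge with head $u$ in some chain of a system in $\cF_u$.
\end{itemize}
Then $|L(u)|\le N\log_2(nN(n+1))=(\log n)^{O(k^2)}$ and $|E(u)|\le N$.

Each edge $e\in E(u)$ gets one \emph{record} for every $t\in L(u)$ and every system $\Sigma=(\Pi_1,\dots,\Pi_r)\in\cF_t$ that contains $e$. The record holds an identifier of $(t,\Sigma)$, the number $r$, the index of the chain containing $e$, the position $\pos(e)$ in that chain, and the numbers
\[
\tau_b(e)=\bigl|\{f\in\Pi_b : (e,f)\text{ is a conflict}\}\bigr|\qquad\text{for } b\in[r].
\]
The oracle stores only these records, sorted by edge. Since $R(f)$ shrinks along $\Pi_b$, the edges counted by $\tau_b(e)$ form a prefix of $\Pi_b$. So for $f\in\Pi_b$, the pair $(e,f)$ is a conflict exactly when $\pos(f)<\tau_b(e)$. Thus, if all edges of a nonempty set have a record for $(t,\Sigma)$, we can test in $\poly(k)$ time whether $\Sigma$ certifies that set.

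\begin{lemma}\label{lem:records}
For every minimal rooted cut $Z$ of size at most $k$, there are a sink $t$ and a system $\Sigma\in\cF_t$ certifying $Z$ such that every edge of $Z$ has a record for $(t,\Sigma)$.
\end{lemma}

\begin{proof}
Take $T$ from Lemma~\ref{lem:rooted} and let $t$ be its leader. By Theorem~\ref{thm:cover}, some $\Sigma\in\cF_t$ certifies $Z$. Let $e\in Z=\delta^-(T)$ and let $u\in T$ be its head. We must show that $t\in L(u)$ and $e\in E(u)$.

Apply Theorem~\ref{thm:cover} again, now with sink $u$. It gives $\Sigma'\in\cF_u$ that certifies $Z$ and satisfies $T=\bigcup_{f\in Z}R_{\Sigma'}(f)$. The leader of a union is the leader of one of its parts, so $t\in L(u)$. Also, $u\in R_{\Sigma'}(e)$ and $(e,e)$ is not a conflict, so $u\notin A_{\Sigma'}(e)$. Hence no edge before $e$ in its chain has head $u$, and $e\in E(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
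The graph $G-F$ is strongly connected exactly when $F$ is a rooted cut neither in $G$ nor in the reverse of $G$. We build the structure above for both graphs, so it remains to decide whether $F$ is a rooted cut.

Look up the records of the edges of $F$. For each nonempty $Z\subseteq F$, and each $(t,\Sigma)$ for which all edges of $Z$ have a record, test whether $\Sigma$ certifies $Z$. If some test succeeds, then $F$ is a rooted cut by Lemma~\ref{lem:sound}. Conversely, if $F$ is a rooted cut, it contains a minimal one, which is nonempty, and some test succeeds by Lemma~\ref{lem:records}.

At most $nN$ edges have records. An edge with head $u$ has at most $N|L(u)|$ records, each of $\poly(k)$ words. So the space is $n(\log n)^{O(k^2)}$, and the query time is $2^k(\log n)^{O(k^2)}=(\log n)^{O(k^2)}$. All preprocessing steps are deterministic and take time polynomial in $N$ and the size of $G$.

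For the last claim, the inequality $x^{2K}\le(2K)!\exp(x)$ with $x=\sqrt{\log n}$ gives
\[
(\log n)^{K}\le(2K)!\,\exp\bigl(\sqrt{\log n}\bigr)=2^{\poly(k)}n^{o(1)}
\]
for every positive integer $K=O(k^2)$.
\end{proof}

\paragraph{Higher Connectivity.}
With $k+\lambda$ in place of $k$, the same bounds hold for deciding whether $G-F$ is $\lambda$-strongly connected, that is, whether all rooted cuts of $G-F$ and of its reverse have size at least $\lambda$. This recovers~\cite[Theorem~5.1]{ASW26}.

We may assume that $G$ itself is $\lambda$-strongly connected. Then $G-F$ has a rooted cut of size less than $\lambda$ exactly when some nonempty $F'\subseteq F$ is contained in a rooted cut of $G$ of size less than $|F'|+\lambda$, and this cut can be taken minimal. By Lemmas~\ref{lem:sound} and~\ref{lem:records}, it suffices to test, for each system with $r<|F'|+\lambda$ chains for which all edges of $F'$ have a record, whether $F'$ is contained in a certified set. View the certified sets as vectors of positions. They are defined by the inequalities $\pos(f_b)\ge\tau_b(f_a)$, and $\tau_b$ is nondecreasing along each chain, so they are closed under coordinatewise minimum and maximum. Add to the record of $e$ the least certified vector containing $e$, if there is one. Any certified vector containing $F'$ is at least each of the vectors stored for $F'$. Hence one exists if and only if all these vectors exist and their coordinatewise maximum contains $F'$.

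\paragraph{Open Questions.}
Logarithmic factors enter the space bound through Lemmas~\ref{lem:thin} and~\ref{lem:rank}. For constant $k$, is there an oracle with $O(n)$ space and $O(1)$ query time? It would also be interesting to reduce the exponent $O(k^2)$ to $O(k)$.

\begin{thebibliography}{KKPW22}

\bibitem[ACP$^+$25]{ACPPS}
M.~Ahi, K.~Choudhary, S.~Pande, Pushpraj, and L.~Saggi.
Maximum-flow and minimum-cut sensitivity oracles for directed graphs.
arXiv:2512.00153, 2025.

\bibitem[ASW26]{ASW26}
A.~Anand, T.~Saranurak, and B.~Wang.
Strong connectivity oracle for multiple failures via rooted flow-augmentation.
arXiv:2611.10191, 2026.

\bibitem[BCR18]{BCR18}
S.~Baswana, K.~Choudhary, and L.~Roditty.
Fault-tolerant subgraph for single-source reachability: General and optimal.
\emph{SIAM Journal on Computing}, 47(1), 2018.

\bibitem[BS19]{BS19}
J.~van den Brand and T.~Saranurak.
Sensitive distance and reachability oracles for large batch updates.
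In \emph{FOCS}, 2019.

\bibitem[Coh97]{Cohen97}
E.~Cohen.
Size-estimation framework with applications to transitive closure and reachability.
\emph{Journal of Computer and System Sciences}, 55(3), 1997.

\bibitem[KKPW22]{KKPW22}
E.~J. Kim, S.~Kratsch, M.~Pilipczuk, and M.~Wahlstr\"om.
Flow-augmentation I: Directed graphs.
arXiv:2111.03450. Preliminary version in \emph{STOC}, 2022.

\bibitem[PQ80]{PQ80}
J.-C. Picard and M.~Queyranne.
On the structure of all minimum cuts in a network and applications.
\emph{Mathematical Programming Study}, 13, 1980.

\end{thebibliography}

\end{document}
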